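\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Non-concavity of the multi-bubble profile]{The multi-bubble
isoperimetric profile of the plane is not concave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies the least perimeter needed to enclose and separate $N$
planar regions of prescribed areas. Whether it is a concave function of the
areas for every $N$ has been an open question since the 1990s. The answer is
shown to be negative for all sufficiently large $N$, in the plane and on the
round two-sphere. No minimizer is identified. Instead, concavity is first
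shown to force the pressure to be almost affine wherever a minimizer
resembles the honeycomb. A sharp perimeter bound for cells of slightly unequal
areas is then used to find areas for which this is impossible.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

The planar soap bubble problem asks for the shortest way to enclose and
separate $N$ regions $E_1,\dots,E_N\subset\R^2$ whose areas
$v=(v_1,\dots,v_N)$ are given. Its value
\begin{equation}\label{e1.1}
I_N(v)=\min\bigl\{P(E);\ |E_i|=v_i,\ i=1,\dots,N\bigr\},
\end{equation}
where $P(E)$ is the total length of the interfaces, is called the multi-bubble
isoperimetric profile. Where they exist, its partial derivatives are the
pressures of the bubbles. The problem is the standard model of a
two-dimensional dry foam, and it has a long history in geometric measure theory
(cf.~\cite{Almgren,Maggi,Morgan,SM} and the literature cited there).

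Minimizers are known explicitly in few cases. These include two regions
\cite{Foisy}, three regions \cite{Wichiramala}, and four regions of equal areas
\cite{PT}. For many regions of equal areas, the honeycomb theorem of Hales
\cite{Hales} gives the leading term of the perimeter. Further bounds are due to
Heppes and Morgan \cite{HM}, and a stability estimate is due to Caroccia and
Maggi \cite{CM}. For general $N$ even the connectedness of the regions is an
open problem.

Concavity of the profile is one of the main tools for such structural
questions. Hutchings \cite{Hutchings} proved it for two regions in $\R^n$. He
deduced that the profile is increasing and that minimizing double bubbles have
no empty chambers, and his results enter the proof of the double bubble
theorem \cite{HMRR}. The Hessian of the profile is also central to the work of
Milman and Neeman \cite{MN1,MN2} on clusters whose number of cells is small
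compared with the dimension. The question whether the profile of Euclidean
space is concave for every number of regions dates from the 1990s
(cf.~\cite{Hutchings,SM,MN2}). To our knowledge it has remained open in every
dimension $n\ge2$.

Our aim is to answer this question in the plane. We prove that \emph{$I_N$ is
not concave when $N$ is sufficiently large}, and that the same holds on the
round sphere $\mathbb{S}^2$. There is a simple reason to doubt concavity.
Consider a symmetric flower, that is, a central bubble surrounded by a ring of
equal petals (cf.~\cite{WCG}). Its perimeter has the form
$c_1\sqrt{A}+c_2\sqrt{A'}$, where $A$ is the total area and $A'$ the central
area, and $c_2<0$ if there are at least seven petals. This proves nothing,
however, because no such flower is known to be minimizing. The main difficulty
is that a counterexample needs lower bounds for \eqref{e1.1}, in a range of $N$
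where the minimizers are unknown.

We get around this difficulty by perturbing a degenerate configuration. One
cell of the honeycomb can be inflated without changing the total length, so the
Hessian of the perimeter with respect to the areas vanishes in many directions.
If the pressure is not constant, this Hessian is given to first order by the
second differences of the pressure, and it is indefinite. Concavity therefore
forces a discrete form of the inequality
\begin{equation}\label{e1.2}
|D^2p|\le K|Dp|^2
\end{equation}
in every nearly hexagonal part of a minimizer. We then prescribe the areas of a
conformal image of a large piece of honeycomb. For these areas every minimizer
is nearly hexagonal apart from $O(\sqrt N)$ cells, and the distribution of its
pressures is known. With a suitable conformal map, this distribution is spread
over too many scales to be compatible with \eqref{e1.2}.

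Three sections follow. In section \ref{sec-2} we quote the regularity theorem
and the hexagonal isoperimetric inequality, and we derive a sharp lower bound
for the perimeter when the areas are nearly equal. In section \ref{sec-3} we
study deformations of a minimizer and prove \eqref{e1.2}. In section
\ref{sec-4} we choose the areas and obtain the main result,
Theorem \ref{thm4.1}.

\section{Preliminaries and perimeter estimates for nearly equal areas}
\label{sec-2}

The letters $C$ and $c$ denote positive constants which may change from line to
line. They are absolute unless stated otherwise. An $N$-cluster $E$ is a family
of disjoint planar sets $E_1,\dots,E_N$ of finite perimeter and finite positive
area. These sets and the exterior $E_0=\R^2\setminus\bigcup_{i\ge1}E_i$ are its
chambers, and $P(E)=\frac12\sum_{i=0}^NP(E_i)$. We put
\[
\gamma=12^{1/4},\qquad \lambda_*=\gamma/3,\qquad b=0.0505 .
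\]
The regular hexagon of unit area has perimeter $2\gamma$ and side $\lambda_*$.

We begin with the existence and regularity theorem
(cf.~\cite{Almgren,Morgan} and \cite[Chapters 29 and 30]{Maggi}).

\begin{theorem}\label{thm2.1}
For $N\ge2$ and $v\in(0,\infty)^N$ the minimum in \eqref{e1.1} is attained.
After a change by null sets, the interfaces of any minimizer form a finite
network of circular arcs and segments, called edges, which meet in threes at
angles of $120^\circ$. Each edge separates two different chambers. There are
pressures $p_0=0,p_1,\dots,p_N$ such that every edge between $E_i$ and $E_j$
has curvature $p_i-p_j$, counted as positive when it bulges out of $E_i$.
\end{theorem}

The network is connected. Otherwise one could translate a part of it until it
touches another part, and obtain a minimizer which violates the theorem. Three
different chambers meet at each vertex, so every bounded face is a Jordan
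domain with at least two edges.

The second quoted result is the hexagonal isoperimetric inequality
\cite[Theorem 4]{Hales}. We need it only for unit area. Let
$\tau(x)=\max\{-\frac12,\min\{x,\frac12\}\}$.

\begin{theorem}\label{thm2.2}
Let $\Gamma$ be a closed, piecewise simple, rectifiable plane curve of length
$L$ and signed area $1$. Divide it into arcs $e$ by $n\ge2$ marked points,
not necessarily distinct, and let $x_e$ be the signed area between $e$ and its
chord. Then
\[
L+\gamma\sum_e\tau(x_e)+b(n-6)-2\gamma\ge0,
\]
and equality holds only if $\Gamma$ is a regular hexagon.
\end{theorem}

The main theorem will be proved by contradiction, from the hypothesis
\begin{equation}\tag{H}
I_N\ \text{is concave on }(0,\infty)^N\ \text{for every }N.
\end{equation}
Our first proposition follows the way concavity is used in \cite{Hutchings}.

\begin{proposition}\label{prop2.1}
{\rm(a)} If $I_{N+1}$ is concave, then so is $I_N$.

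{\rm(b)} If {\rm(H)} holds, then all chambers $E_0,\dots,E_N$ of a minimizer
are connected.
\end{proposition}

\begin{proof}
Merging the last chamber with the exterior, or adding a distant disc, shows
that $I_N(v)\le I_{N+1}(v,s)\le I_N(v)+2\sqrt{\pi s}$. Letting $s\to0$ gives
(a).

Assume (H). A nonnegative concave function on the orthant is locally Lipschitz
and nondecreasing in each variable. If $E_0$ had a bounded component, we could
add it to an adjacent chamber. This would increase an area and strictly
decrease the perimeter, which is impossible.

Suppose that $E_N$, say, is disconnected. The concave function
\[
\phi(s)=I_{N+1}(v_1,\dots,v_{N-1},v_N-s,s),\qquad 0<s<v_N,
\]
is at least $I_N(v)$, as one sees by merging the last two chambers. It equals
$I_N(v)$ when $s$ is the area of a component of $E_N$. Hence
$\phi\equiv I_N(v)$. In a minimizer for $\phi(s)$, the last chamber shares a
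length of at least $2\sqrt{\pi s}/(N+1)$ with some other chamber. Merging these
two gives $I_N(v')\le I_N(v)-2\sqrt{\pi s}/(N+1)$ for some $v'$ with
$|v'-v|\le2s$. For small $s$ this contradicts the Lipschitz bound.
\end{proof}

A \emph{cell} is a Jordan domain $F$ bounded by $n\ge2$ circular arcs or
segments. If it has area $s^2$ and perimeter $L$, its deficit is
\begin{equation}\label{e2.1}
D(F)=L+\gamma\sum_e s\,\tau(x_e/s^2)+bs(n-6)-2\gamma s .
\end{equation}
By Theorem \ref{thm2.2} and scaling, $D(F)\ge0$. An arc of length $\ell_e$
satisfies $|x_e|\le\ell_e^2/(2\pi)$, so that
\begin{equation}\label{e2.2}
\gamma s\,|\tau(x_e/s^2)|\le\frac{\gamma}{2\sqrt\pi}\,\ell_e\le0.53\,\ell_e .
\end{equation}
A cell is called \emph{$\delta$-regular} if, after scaling to unit area, it has
six edges of length at most $1$ and curvature at most $\delta$ in modulus, and
its vertices lie within $\delta$ of the corresponding vertices of a regular
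hexagon of unit area. The next result is a stability estimate of the kind
proved in \cite{CM}. We need explicit constants.

\begin{proposition}\label{prop2.2}
Let $F$ be a cell of unit area.

{\rm(a)} We have $n+L\le C(1+D(F))$. For every $\delta>0$ there is
$c_\delta>0$ such that $D(F)\ge c_\delta$ unless $F$ is $\delta$-regular.

{\rm(b)} There is $\delta_0>0$ such that, if $F$ is $\delta_0$-regular and its
chords have lengths $\lambda_e$, then
\begin{equation}\label{e2.3}
D(F)\ge\sum_e\Bigl[\frac14(\lambda_e-\lambda_*)^2+20\,x_e^2\Bigr].
\end{equation}
\end{proposition}

\begin{proof}
The first claim in (a) follows from \eqref{e2.2}. Let $D(F_k)\to0$. Then $n$
and $L$ are bounded, and each arc turns by at most $2\pi$. After translations,
a subsequence of the boundaries converges to a closed curve made of $n$ arcs,
some of which may be points, and this curve gives equality in
Theorem \ref{thm2.2}. It is thus a regular hexagon. All its corners are marked
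and all $x_e$ vanish, so $n=6$. Hence the cells of the subsequence are
eventually $\delta$-regular, and (a) follows.

In the proof of (b), $o(1)$ denotes quantities that tend to zero with
$\delta_0$. Let $\bar\lambda$ be the mean of the $\lambda_e$, and put
\[
X=\sum_ex_e,\qquad Y=\sum_ex_e^2,\qquad Z=\sum_e(\lambda_e-\bar\lambda)^2 .
\]
The hexagon formed by the chords has area $1-X$. This is at most the area of
the hexagon with the same sides which is inscribed in a circle. The latter area
is a smooth symmetric function of the sides, so for fixed $\bar\lambda$ its
second order variation is a multiple of $Z$. For alternating sides
$\bar\lambda\pm t$ it equals $\frac{\sqrt3}4(6\bar\lambda^2-2t^2)$. Therefore
\[
1-X\le\frac{(6\bar\lambda)^2}{4\gamma^2}
-\Bigl(\frac{\sqrt3}{12}-o(1)\Bigr)Z .
\]
Taking square roots gives
\[
6\bar\lambda\ge2\gamma-\gamma X+\Bigl(\frac{\sqrt3\gamma}{12}-o(1)\Bigr)Z
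-\Bigl(\frac\gamma4+o(1)\Bigr)X^2 .
\]
Moreover $L=6\bar\lambda+(6\lambda_*^{-3}+o(1))Y$ and $X^2\le6Y$. Since
$6\lambda_*^{-3}>25.1$, $\frac32\gamma<2.8$ and $\sqrt3\gamma/12>0.268$, we get
\[
D(F)=L+\gamma X-2\gamma\ge22\,Y+0.26\,Z .
\]
It follows that $6(\bar\lambda-\lambda_*)=-\gamma X+O(D(F))$. As
$\gamma^2<3.5$, this gives $6(\bar\lambda-\lambda_*)^2\le4Y+o(1)D(F)$. The
right-hand side of \eqref{e2.3} is thus at most $0.25\,Z+21\,Y+o(1)D(F)$, which
is at most $D(F)$ for small $\delta_0$.
\end{proof}

We now sum the deficits. The point of the following estimate is that the
unequal areas cause no error of order $N$.

\begin{theorem}\label{thm2.3}
Assume {\rm(H)}. There is an absolute constant $\epsilon_0>0$ with the
following property. If $N\ge2$ and $|v_i-1|\le\epsilon_0$ for all $i$, and if
$E$ is a minimizer with $n_0$ exterior edges, then
\begin{equation}\label{e2.4}
2I_N(v)\ge2\gamma\sum_{i=1}^N\sqrt{v_i}+\frac14\sum_{i=1}^ND(E_i)+bn_0 .
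\end{equation}
\end{theorem}

\begin{proof}
By Proposition \ref{prop2.1}, each $E_i$ with $i\ge1$ is a cell. Let it have
$n_i$ edges, and put $s_i=\sqrt{v_i}$. Euler's formula gives
$\sum_{i\ge1}(n_i-6)=-6-n_0$. For an edge $e$ between two cells $E_i$ and
$E_j$, with $x_e$ measured from $E_i$, put
\[
R_e=\gamma\bigl[s_i\tau(x_e/s_i^2)-s_j\tau(x_e/s_j^2)\bigr].
\]
We sum \eqref{e2.1} over the cells, add the length of the exterior edges, and
use \eqref{e2.2} on those edges. The result is
\begin{equation}\label{e2.5}
2P(E)-2\gamma\sum_is_i\ge\sum_iD(E_i)+bn_0-\sum_e|R_e|
-b\sum_i|s_i-1|\,|n_i-6| .
\end{equation}

We always have $|R_e|\le C\epsilon_0$. If $E_i$ is not $\delta_0$-regular,
then $n_i\le CD(E_i)$ by Proposition \ref{prop2.2}(a). The negative terms in
\eqref{e2.5} which involve such a cell add up to at most
$C\epsilon_0n_i\le\frac34D(E_i)$, provided that $\epsilon_0$ is small.

It remains to treat an edge $e$ between two $\delta_0$-regular cells. Here
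\[
|R_e|\le(1+C\epsilon_0)\,\gamma\,|x_e|\,|s_i-s_j| .
\]
By the rescaled form of \eqref{e2.3}, this edge contributes to $D(E_i)+D(E_j)$
at least $1-C\epsilon_0$ times
\begin{align*}
\frac14(\lambda_e-\lambda_*s_i)^2+\frac14(\lambda_e-\lambda_*s_j)^2+40x_e^2
&\ge\frac{\lambda_*^2}8(s_i-s_j)^2+40x_e^2\\
&\ge\frac{2\sqrt5}3\,\gamma\,|x_e|\,|s_i-s_j| .
\end{align*}
Since $\frac34\cdot\frac{2\sqrt5}3>1$, three quarters of this contribution
absorb $|R_e|$. This proves \eqref{e2.4}.
\end{proof}

\section{Pressure estimates}\label{sec-3}

Hypothesis (H) is in force throughout this section. We first show that, for
generic areas, it imposes a sign on all infinitesimal deformations of a
minimizer through equilibria. We then test this sign with deformations
supported in a nearly hexagonal patch.

\subsection{Deformations of a minimizer}\label{sec-3.1}

By an \emph{admissible deformation} of a minimizer $E$ we mean a smooth family
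of networks of circular arcs, of the same combinatorial type as $E$, together
with smooth functions $p_i^t$ with $p_0^t=0$, subject to the following
conditions. At $t=0$ they reduce to $E$ and its pressures. The angles at the
vertices are $120^\circ+O(t^2)$. An edge between chambers $i$ and $j$ has
curvature $p_i^t-p_j^t+O(t^2)$. A dot denotes the derivative at $t=0$.

\begin{proposition}\label{prop3.1}
Let $N\ge2$. For all $v$ in a dense open subset of $(0,\infty)^N$, the profile
is differentiable at $v$, and there is a minimizer with pressures
$p=\nabla I_N(v)$ such that every admissible deformation satisfies
\begin{equation}\label{e3.1}
\sum_{i=1}^N\dot p_i\,\dot v_i\le0 .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{prop2.1}, a minimizer is a connected trivalent plane graph
with $N+1$ labelled faces. There are finitely many combinatorial types of such
graphs. For each type, describe a network by the vector $y$ which consists of
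the positions of the vertices and of the numbers $\tan(\alpha_e/2)$, where
$2\alpha_e$ is the signed angle through which the edge $e$ turns. The embedded
networks of this type, with distinct directions at each vertex, form an open
semialgebraic set. On it the length $P(y)$ and the vector of areas $A(y)$ are
analytic, and they are built from semialgebraic functions and $\arctan$. The
differential $dA$ is onto, because the edges can be bent independently.

The set of pairs $(v,y)$ such that $y$ is a minimizer for $v$ is therefore
definable in the o-minimal structure $\R_{\rm an}$ \cite{vdD1}. We use two
standard properties of such structures \cite[Chapters 6 and 7]{vdD2}. A
definable family of nonempty sets has a definable selection, and a definable
map on an open set is of class $C^2$ on a dense open subset. They yield a
choice of minimizers $y(v)$ which is $C^2$, and of locally constant type, on a
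dense open set.

On this set $A(y(v))=v$, $P(y(v))=I_N(v)$, and $\nabla P=dA^Tp$. Hence
$p=\nabla I_N$. Let $H$ be the Hessian of $P-p\cdot A$ with respect to $y$.
Differentiating the equilibrium equation in $v$ gives $Hy'=dA^TD^2I_N$. Along
an admissible deformation, the first variation formula shows that
$\nabla P-dA^Tp^t=O(t^2)$. Thus $H\dot y=dA^T\dot p$. Since $\dot v=dA\,\dot y$
and $dA\,y'$ is the identity,
\[
\dot p\cdot\dot v=(H\dot y)\cdot(y'\dot v)=\dot y\cdot(Hy'\dot v)
=\dot v\cdot D^2I_N(v)\,\dot v\le0 . \qedhere
\]
\end{proof}

\subsection{Second differences on a hexagonal patch}\label{sec-3.2}

Let $E$ be a minimizer given by Proposition \ref{prop3.1}. Let $B_r$ be the
ball of radius $r$ about the origin in the triangular lattice, for the graph
distance, and put $S=B_{r-1}$. An \emph{$(r,\delta)$-patch} is a family of
$\delta$-regular cells of $E$, with areas within $\delta$ of $1$, which is
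indexed by $B_r$ in such a way that adjacency of cells is adjacency in the
lattice. Adjacent cells share a whole edge. For fixed $r$ and $\delta\to0$, a
patch therefore approaches a piece of a regular honeycomb. The distance between
neighboring centers of that honeycomb is $d=\sqrt3\lambda_*$.

In this subsection $K$ denotes constants that depend only on $r$, and $\delta$
is small in terms of $r$. For any quantity attached to the cells we write
$a_{ij}=a_i-a_j$. Let $e=ij$ be a lattice edge with at least one end in $S$,
and let $k,l$ be the two common neighbors of $i$ and $j$. Define
\[
\sigma_e=p_i+p_j-p_k-p_l,\qquad \mu_i=\max_{e\ni i}|\sigma_e|\quad(i\in S).
\]
Let $\kappa$ be the largest value of $|p_{ij}|$ over adjacent $i,j\in B_r$.
Sums over $e$ run over the lattice edges with an end in $S$, and vectors in
$\R^S$ are extended by zero.

\begin{proposition}\label{prop3.2}
There is a subspace $\mathcal A\subset\R^S$ of codimension at most $6r$ such
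that
\begin{equation}\label{e3.2}
\sum_{e=ij}\sigma_e\,a_{ij}^2\ge-K\kappa^2|a|^2\qquad\forall a\in\mathcal A .
\end{equation}
\end{proposition}

\begin{proof}
We use the description of an equilibrium foam by quadratic functions
(cf.~\cite{Moukarzel,MN2}). Place the origin in the central cell, and let
$\nu_{ij}$ be the unit normal pointing from $E_i$ into $E_j$. For a point $x_0$
of the edge between these cells, the function
\[
f_{ij}(x)=\tfrac12p_{ij}|x-x_0|^2+\nu_{ij}(x_0)\cdot(x-x_0)
\]
vanishes on that edge and has gradient $\nu_{ij}$ there. At a vertex, the sum
$f_{ij}+f_{jk}+f_{ki}$ has zero value, gradient and Hessian, so it vanishes
identically. Hence $f_{ij}=f_i-f_j$ on the patch, with
\[
f_i(x)=\tfrac12p_i|x|^2-z_i\cdot x+w_i,\qquad |z_{ij}|^2-2p_{ij}w_{ij}=1 .
\]
The left-hand side of the last identity is the value of $|\nabla f_{ij}|^2$ on
the zero set of $f_{ij}$.

Replace $f_i$ by $f_i+t\varphi_i$, where
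$\varphi_i(x)=\frac12q_i|x|^2-\zeta_i\cdot x+a_i$, and $\varphi_i=0$ for
$i\notin S$. Move the edges and vertices with the zero sets of the differences.
Suppose that
\begin{equation}\label{e3.3}
z_{ij}\cdot\zeta_{ij}-w_{ij}q_{ij}=p_{ij}a_{ij}
\qquad\text{for all edges $ij$ with an end in $S$}.
\end{equation}
Then the perturbed differences have gradients of length $1+O(t^2)$ on their
zero sets, and these gradients add up to zero at each vertex. So we have an
admissible deformation with $\dot p=q$.

We claim that the left-hand side of \eqref{e3.3} is an injective function of
$(\zeta,q)$. For the regular honeycomb with centers $x_i$ one can take
$z_i=x_i/d$ and $w_i=|x_i|^2/(2d)$. Suppose that the left-hand side vanishes
and that $(\zeta,q)\ne0$. Let $i$ be the point of the support of $(\zeta,q)$
which maximizes a generic linear function. Three consecutive neighbors $j$ of
$i$ lie outside the support. These three points and $i$ do not lie on a circle
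or a line, so the three vectors $(z_{ij},w_{ij})$ are linearly independent.
This forces $(\zeta_i,q_i)=0$, a contradiction. Injectivity persists, with a
uniform bound, for small $\delta$. Thus every solution of \eqref{e3.3}
satisfies
\begin{equation}\label{e3.4}
|\zeta|+|q|\le K\kappa|a| .
\end{equation}
The system has $4|S|$ unknowns and $3|S|+6r-3$ equations. By \eqref{e3.4} a
solution is determined by $a$. The vectors $a$ which occur therefore form a
subspace $\mathcal A$ of codimension at most $6r$.

We now compute $\dot p\cdot\dot v$. The edge $ij$, whose length we denote by
$\ell_{ij}$, moves in the direction $\nu_{ij}$ with velocity
$-\varphi_{ij}=-a_{ij}+O(K\kappa|a|)$. By \eqref{e3.4},
\[
\dot p\cdot\dot v=-\sum_{e=ij}\ell_{ij}q_{ij}a_{ij}+O(K\kappa^2|a|^2).
\]
For $i\in S$, the Gauss--Bonnet formula for the deformed hexagon reads
$\sum_j\ell^t_{ij}p^t_{ij}=O(t^2)$. Hence
$\sum_j\ell_{ij}q_{ij}=-\sum_jp_{ij}\dot\ell_{ij}$. Multiplying by $a_i$ and
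summing over $i$, we obtain
\[
\dot p\cdot\dot v=\sum_{e=ij}p_{ij}a_{ij}\dot\ell_{ij}+O(K\kappa^2|a|^2).
\]
At the vertex where the edge $ij$ meets $E_k$, its outward unit tangent is
$(\nu_{ik}+\nu_{jk})/\sqrt3$. The velocity of this vertex has the components
$-a_{ik}$ and $-a_{jk}$ along these two normals, up to $O(K\kappa|a|)$. Adding
the contributions of the two ends gives
\[
\dot\ell_{ij}=\frac2{\sqrt3}(a_k+a_l-a_i-a_j)+O(K\kappa|a|).
\]
Finally, we have the identity
\[
\sum_{e=ij}p_{ij}a_{ij}(a_k+a_l-a_i-a_j)=-\sum_{e=ij}\sigma_ea_{ij}^2 .
\]
Indeed, on both sides the coefficient of $a_i^2$ is
$-\sum_jp_{ij}=-\sum_{e\ni i}\sigma_e$, and the coefficient of $a_ia_j$ is
$2\sigma_{ij}$ for adjacent $i,j$ and zero otherwise. Thus
\[
\dot p\cdot\dot v=-\frac2{\sqrt3}\sum_{e=ij}\sigma_ea_{ij}^2
+O(K\kappa^2|a|^2),
\]
and \eqref{e3.2} follows from \eqref{e3.1}.
\end{proof}

The next proposition says that the pressure has a saddle at each cell where it
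is not nearly affine.

\begin{proposition}\label{prop3.3}
There are absolute constants $\beta\in(0,1)$ and $C_0$ with the following
property. If $i\in S$ and $\mu_i>C_0\kappa^2$, then
$|\sum_{e\ni i}\sigma_e|\le\frac12\beta\mu_i$, and there are four edges at $i$
with $|\sigma_e|\ge\beta\mu_i$ on which the signs of $\sigma_e$ alternate in
cyclic order.
\end{proposition}

\begin{proof}
Number the neighbors of $i$ counterclockwise by $j\in\mathbb Z/6\mathbb Z$, and
put $u_j=p_j-p_i$. Then $\sigma_j=u_j-u_{j-1}-u_{j+1}$. This map multiplies the
Fourier mode of frequency $k$ by $1-2\cos(k\pi/3)$, which vanishes only for
$k=\pm1$. Let $\nu_0$ be the outer normal of $E_i$ at the midpoint of edge $0$,
and let $\nu_j$ be its rotation through $j\pi/3$. Then
$\sum_j\sigma_j\nu_j=0$. Separating the frequencies $\pm1$ of $u$, we find a
vector $G_i\in\R^2$ such that
\begin{equation}\label{e3.5}
u_j=d\,G_i\cdot\nu_j+u_j',\qquad |G_i|\le C\kappa,\qquad |u_j'|\le C\mu_i,
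\end{equation}
and $\sum_ju_j'=-\sum_j\sigma_j$.

The normal turns through exactly $\pi/3$ at each vertex, so along edge $j$ it
equals $\nu_j+O(\kappa)$. Its integral over $\partial E_i$ vanishes, whence
$\sum_j\ell_{ij}\nu_j=O(\kappa)$. The Gauss--Bonnet formula gives
$\sum_j\ell_{ij}u_j=0$, and therefore $\sum_j\ell_{ij}u_j'=O(\kappa^2)$. Since
$\ell_{ij}=\lambda_*+O(\delta)$, we conclude that
\begin{equation}\label{e3.6}
\Bigl|\sum_j\sigma_j\Bigr|\le C(\delta\mu_i+\kappa^2).
\end{equation}

Let $V$ be the space of vectors $\xi\in\R^6$ with $\sum_j\xi_j=0$ and
$\sum_j\xi_j\nu_j=0$. A nonzero $\xi\in V$ has at least four cyclic sign
changes. Otherwise some affine function on $\R^2$ would have the sign of
$\xi_j$ at $\nu_j$ whenever $\xi_j\ne0$, contrary to the two relations. By
compactness there is $\beta>0$ such that every vector of maximum norm $1$
within distance $\beta$ of $V$ has four alternating entries of modulus at least
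$\beta$. The distance from $\sigma/\mu_i$ to $V$ is at most
$C|\sum_j\sigma_j|/\mu_i$. Both assertions now follow from \eqref{e3.6}, for
$\delta$ small and $C_0$ large.
\end{proof}

Proposition \ref{prop3.2} limits the number of saddles in a patch. We show that
it excludes a saddle at the center. The last step of the proof is the sign
count from Cauchy's rigidity theorem (cf.~\cite{AZ}). A related use of
planarity for discrete harmonic functions can be found in \cite{BCG}.

\begin{theorem}\label{thm3.1}
There are absolute constants $r$, $\delta_1$ and $K$ such that, for
$\delta\le\delta_1$, the central cell $o$ of every $(r,\delta)$-patch satisfies
\[
\mu_o\le K\kappa^2 .
\]
\end{theorem}

\begin{proof}
We may assume $\kappa>0$. Let $K_1$ be the constant in \eqref{e3.2}. The number
of edges is bounded in terms of $r$. So there is a number $\theta$ with
\[
(C_0+3K_1)\kappa^2\le\theta\le K\kappa^2
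\]
such that no $|\sigma_e|$ lies in $(\beta\theta,\theta]$. Call $e$ a
\emph{crease} if $|\sigma_e|>\theta$, and call $i\in S$ \emph{active} if it is
an end of a crease. Let each active vertex choose four edges as in
Proposition \ref{prop3.3}. By the choice of $\theta$, all chosen edges are
creases. We have to show that $o$ is not active.

Let $n$ be the number of active vertices. The chosen edges form a planar graph
with at most $n+6r$ vertices, so there are at most $3n+18r$ of them. Since $4n$
choices were made, at least $n-18r$ edges are chosen by both of their ends. For
such an edge $e'=ij$, let $a$ be supported on $\{i,j\}$, with $a_i=1$ and
$a_j=\sgn\sigma_{e'}$. Proposition \ref{prop3.3} gives
\[
-\sum_{e=kl}\sigma_ea_{kl}^2
=2|\sigma_{e'}|-\sum_{e\ni i}\sigma_e-\sum_{e\ni j}\sigma_e
\ge|\sigma_{e'}|>\frac\theta2|a|^2 .
\]
We can select at least $c(n-18r)$ of these vectors whose supports are disjoint
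and not adjacent. Inequality \eqref{e3.2} fails for every nonzero vector in
their span, so the span has dimension at most $6r$. Hence $n\le C_1r$, where
$C_1$ is absolute.

Suppose that $o$ is active. For large $r$ there is an integer
$r'\in[r/2,r-1]$ such that at most $3C_1$ active vertices lie at distance $r'$
from $o$. Consider the creases with both ends in $B_{r'}$, and let $\Gamma$ be
the component of $o$ in the graph they form. Let $\Gamma$ have $n'$ vertices,
of which $n''\le3C_1$ lie at distance $r'$ from $o$. Around each of its other
vertices, $\sigma_e$ changes sign at least four times.

We count these sign changes by faces, including the outer face. A face whose
boundary walk has length $k$, necessarily $k\ge3$, accounts for at most
$\min\{k,2k-4\}$ of them. By Euler's formula the numbers $2k-4$ add up to
$4n'-8$. Hence
\[
4(n'-n'')\le4n'-8-\sum_{\text{faces}}(k-4)_+ .
\]
It follows that $n''>0$, and that every face has $k\le12C_1$. But if $n''>0$,
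then $\Gamma$ has Euclidean diameter at least $r/3$ in the lattice with unit
edges, and its outer face has $k\ge r/3$. This is a contradiction once $r$ is
fixed large enough.
\end{proof}

We end this section by restating Theorem \ref{thm3.1} in the form
\eqref{e1.2}. Let $x_i$ be the barycenter of $E_i$, and put $r_1=2r+4$. Let
$\kappa_i$ be the largest modulus of the curvature of an edge which meets the
disc $B(x_i,r_1)$.

\begin{proposition}\label{prop3.4}
Let $\delta$ be sufficiently small. Suppose that all chambers which meet
$B(x_i,r_1)$ are $\delta$-regular cells with areas within $\delta$ of $1$. Then
the vectors defined by \eqref{e3.5} satisfy $|G_i|\le C\kappa_i$ and, for every
neighbor $j$ of $i$,
\begin{align}
|G_j-G_i|&\le C\kappa_i^2,\label{e3.7}\\
|p_j-p_i-G_i\cdot(x_j-x_i)|&\le C\delta|G_i|+C\kappa_i^2 .\label{e3.8}
\end{align}
The constants are independent of $\delta$.
\end{proposition}

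\begin{proof}
Fix a regular honeycomb with a tile close to $E_i$. By induction on the number
of steps from $i$, each cell within $r+1$ steps is $C\delta$-close to a tile,
and adjacent cells are close to adjacent tiles. Distinct cells are close to
distinct tiles, because they are disjoint. So $i$ and its neighbors are centers
of $(r,\delta)$-patches, and these patches lie in the disc.

Theorem \ref{thm3.1} and \eqref{e3.5} give
$p_j-p_i=d\,G_i\cdot\nu_{ij}+O(\kappa_i^2)$ at every point of the edge $ij$.
This implies \eqref{e3.8}, since $x_j-x_i=d\nu_{ij}+O(\delta)$. The same
formula holds for the edges of $E_j$, with $G_j$ in place of $G_i$. At a vertex
$ijk$ we have $\nu_{ik}=\nu_{ij}+\nu_{jk}$. Comparing the formulas there shows
that the components of $G_j-G_i$ along $\nu_{ij}$ and $\nu_{jk}$ are
$O(\kappa_i^2)$. This is \eqref{e3.7}.
\end{proof}

\section{Failure of concavity}\label{sec-4}

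We keep hypothesis (H) until the contradiction is reached. The number $\delta$
is now fixed, so small that Proposition \ref{prop3.4} applies and that
\eqref{e4.8} below holds. Constants may depend on $\delta$, except where they
multiply $\delta$. Let $R$ be large, and put
\[
\rho=(\log R)^{1/40},\qquad \epsilon=\rho^{-2},\qquad m=\rho^{20},\qquad
\Lambda=R\rho^{-6}.
\]

\subsection{The choice of the areas}\label{sec-4.1}

Conformal images of the honeycomb are familiar in the physics of foams
(cf.~\cite{DWC}). We use one of them as a competitor. On the unit square of the
complex plane, consider the harmonic function
\[
h(\xi+\mathrm i\eta)=\operatorname{Re}e^{-m(\xi+\mathrm i\eta)}
=e^{-m\xi}\cos(m\eta).
\]
Let $Q_1,\dots,Q_N$ be the tiles of a regular honeycomb with cells of unit area
which are contained in $[0,R]^2$. Then $N=R^2+O(R)$.

\begin{proposition}\label{prop4.1}
There is a vector $v$ in the dense open set of Proposition \ref{prop3.1} such
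that
\begin{equation}\label{e4.1}
\log\sqrt{v_i}=\epsilon h(z/R)+O(m/R)\qquad\forall z\in Q_i,
\end{equation}
and such that the minimizer $E$ given by that proposition has the following
properties. First,
\begin{equation}\label{e4.2}
\sum_{i=1}^ND(E_i)+n_0\le CR .
\end{equation}
Second, with $p_i^*=\gamma/(2\sqrt{v_i})$ and $0<\alpha\le\epsilon_0/2$,
\begin{equation}\label{e4.3}
\#\{i;\ |p_i-p_i^*|>\alpha\}\le CR\alpha^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Phi$ be holomorphic with $\Phi'(z)=\exp(\epsilon e^{-mz/R})$. It is
injective on $[0,R]^2$, since $\operatorname{Re}\Phi'>0$ there. We have
$\log|\Phi'(z)|=\epsilon h(z/R)$. The oscillation $\omega_i$ of this function
on $Q_i$ is at most $C(m/R)\min_{z\in Q_i}e^{-m\operatorname{Re}z/R}$. Thus
$\sum_i\omega_i\le CR$, with a constant that does not depend on $m$.

The areas $v_i=|\Phi(Q_i)|$ satisfy \eqref{e4.1}, and the perimeter of
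$\Phi(Q_i)$ is at most $2\gamma\sqrt{v_i}+C\omega_i$. The outer boundary of the
union of these sets has length at most $CR$. Therefore
\begin{equation}\label{e4.4}
I_N(v)\le\gamma\sum_i\sqrt{v_i}+CR .
\end{equation}
Since $I_N$ is continuous, we can move $v$ into the dense open set without
losing \eqref{e4.1} or \eqref{e4.4}. Theorem \ref{thm2.3} then gives
\eqref{e4.2}.

Put $t_i=-\alpha\sgn(p_i-p_i^*)$ if $|p_i-p_i^*|>\alpha$, and $t_i=0$
otherwise. By Taylor's formula, Theorem \ref{thm2.3}, concavity and
\eqref{e4.4},
\begin{align*}
\sum_i\Bigl(\gamma\sqrt{v_i}+p_i^*t_i-\frac12t_i^2\Bigr)
&\le I_N(v+t)\le I_N(v)+p\cdot t\\
&\le\gamma\sum_i\sqrt{v_i}+CR+p\cdot t .
\end{align*}
Each index with $t_i\ne0$ contributes at least $\alpha^2/2$ to
$\sum_i[(p_i^*-p_i)t_i-\frac12t_i^2]$. This proves \eqref{e4.3}.
\end{proof}

We next show that the distances $|p_i-\gamma/2|$ are spread over many scales.

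\begin{proposition}\label{prop4.2}
For every $s\ge0$, the number of cells with
\begin{equation}\label{e4.5}
s-R^{-1/2}\le|p_i-\gamma/2|\le20s+R^{-1/2}
\end{equation}
is at most $CR^2/m$.
\end{proposition}

\begin{proof}
By \eqref{e4.3}, all but $CR^{3/2}\le CR^2/m$ cells satisfy
$|p_i-p_i^*|\le R^{-1/4}$. Put $s'=2s/(\gamma\epsilon)$. If one of these cells
also satisfies \eqref{e4.5}, then \eqref{e4.1} shows that
\begin{equation}\label{e4.6}
s'/2-R^{-1/5}\le|h|\le40s'+R^{-1/5}
\end{equation}
on $Q_i/R$. It suffices to prove that \eqref{e4.6} defines a subset of the unit
square of measure at most $C/m$.

The set where $|\cos(m\eta)|<1/m$ has measure at most $C/m$. Elsewhere
$|h|\ge e^{-m}/m\ge2R^{-1/5}$, and \eqref{e4.6} implies $s'/3\le|h|\le80s'$.
For fixed $\eta$, this confines $\xi$ to an interval of length $(\log240)/m$.
\end{proof}

\subsection{The pressure away from the defects}\label{sec-4.2}

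Call a cell \emph{good} if it is $\delta$-regular, has no exterior edge, and
satisfies $|p_i-\gamma/2|\le3\epsilon$. Call it \emph{bad} otherwise. We have
$|p_i^*-\gamma/2|\le2\epsilon$. So by Propositions \ref{prop2.2}(a) and
\ref{prop4.1}, there are at most $CR\rho^4$ bad cells, and the sum of their
perimeters is at most $CR\rho^4$. Let $\mathcal B$ be the closure of the union
of the exterior and the bad cells. Its boundary can be covered by $CR\rho^4$
unit discs.

The estimates of Proposition \ref{prop3.4} involve the largest curvature in a
neighborhood of the cell. Away from $\mathcal B$, this can be replaced by the
gradient at the cell itself.

\begin{proposition}\label{prop4.3}
If $\dist(x_i,\mathcal B)\ge\rho/2$, then $|G_i|\le C\epsilon$ and
$\kappa_i\le C|G_i|+R^{-2}$.
\end{proposition}

\begin{proof}
Let $M(s)$ be the largest modulus of the curvature of an edge which meets
$B(x_i,s)$. Then $M(\rho/4)\le6\epsilon$, and hence $|G_i|\le C\epsilon$. Let
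$s\le\rho/4-2r_1$. Any cell whose closure meets $B(x_i,s)$ is joined to $E_i$
by a chain of at most $C\rho$ adjacent cells with barycenters in $B(x_i,s+1)$.
Summing \eqref{e3.7} along the chain and then using \eqref{e3.8}, we get
\[
M(s)\le C_2|G_i|+C_2\rho\,M(s+2r_1)^2
\]
with a constant $C_2\ge1$. Put $U_k=C_2\rho\,M(\rho/4-2kr_1)$ and
$W=C_2^2\rho|G_i|$. Then $U_{k+1}\le W+U_k^2$. Both $U_0$ and $W$ are at most
$1/8$ for large $R$, because $\rho\epsilon\to0$. By induction,
$U_k\le2W+\frac12\,4^{-2^k}$. For $k=\lfloor\rho/(10r_1)\rfloor$ we have
$4^{-2^k}\le R^{-2}$ and $\rho/4-2kr_1\ge r_1$, and the claim follows.
\end{proof}

We can now show that many cells have their pressures at a single scale.

\begin{proposition}\label{prop4.4}
There is $s\ge0$ such that at least $c\Lambda^2$ cells satisfy \eqref{e4.5}.
\end{proposition}

\begin{proof}
For a point $x$ in a good cell, call a unit vector $\mathbf n$ \emph{free} if
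the segment $[x,x+\Lambda\mathbf n]$ stays at distance at least $\rho$ from
$\mathcal B$. For fixed $\mathbf n$, the points at which $\mathbf n$ is not
free have total area at most $CR\rho^4\cdot\Lambda\rho=CR^2/\rho$. The good
cells have total area at least $R^2/2$. By Fubini's theorem, there is a point
$x$ of a good cell $E_i$ at which at least nine tenths of all directions are
free. Put
\[
G=G_i,\qquad g=|G|+R^{-2},\qquad T=\min\{\Lambda,\sqrt\epsilon/g\}.
\]
Since $g\le C\epsilon$, we have $T\ge c\rho$.

Let $\mathbf n$ be free, let $0\le t\le T$, and let $x+t\mathbf n$ lie in the
closure of $E_j$. The cells $E_i$ and $E_j$ are joined by a chain of at most
$CT$ adjacent cells whose closures meet the segment. Propositions
\ref{prop3.4} and \ref{prop4.3} apply to all of them. As long as $|G_k|\le2g$,
each step changes $G_k$ by at most $Cg^2$. Since $Tg\le\sqrt\epsilon$ is small,
induction shows that along the whole chain
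\begin{equation}\label{e4.7}
|G_k-G|\le C\sqrt\epsilon\,g,\qquad \kappa_k\le Cg .
\end{equation}
We sum \eqref{e3.8} along the chain and use $x_j-x_i=t\mathbf n+O(1)$. This
gives
\begin{equation}\label{e4.8}
|p_j-p_i-t\,G\cdot\mathbf n|
\le C\Bigl(\delta+\sqrt\epsilon+\frac1T\Bigr)gT\le\frac{gT}{100}.
\end{equation}
The constant $C$ here does not depend on $\delta$, so the last inequality holds
for a fixed small $\delta$ and all large $R$.

We claim that $T=\Lambda$. Otherwise $g>\sqrt\epsilon/\Lambda\ge2R^{-2}$, so
that $|G|\ge g/2$. One third of all directions satisfy
$G\cdot\mathbf n\ge|G|/2$, and one of them is free. With $t=T$, \eqref{e4.8}
gives $p_j-p_i\ge gT/5=\sqrt\epsilon/5$. This is impossible, since both cells
are good and $\epsilon$ is small.

If $|G|\le R^{-2}$, then by \eqref{e4.8} every cell which meets a free segment
has $|p_j-p_i|\le C/R$. These segments cover an area of at least $c\Lambda^2$,
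and we take $s=|p_i-\gamma/2|$.

If $|G|>R^{-2}$, choose the sign $\pm$ so that $\pm(p_i-\gamma/2)\ge0$.
Consider the points $x+t\mathbf n$ with $\mathbf n$ free,
$\pm G\cdot\mathbf n\ge|G|/2$ and $\Lambda/2\le t\le\Lambda$. They cover an
area of at least $c\Lambda^2$. By \eqref{e4.8}, the cells which contain them
satisfy
\[
g\Lambda/10\le\pm(p_j-p_i)\le2g\Lambda .
\]
So \eqref{e4.5} holds for these cells with $s=|p_i-\gamma/2|+g\Lambda/10$. In
both cases the number of cells is at least $c\Lambda^2$, because each cell has
area at most $2$.
\end{proof}

\subsection{The main result}\label{sec-4.3}

We now drop hypothesis (H) and state the main result of the paper. For
$v\in(0,\infty)^N$ with $\sum_iv_i<4\pi$, let $J_N(v)$ be the profile defined
as in \eqref{e1.1} on the unit sphere $\mathbb S^2$.

\begin{theorem}\label{thm4.1}
There is an integer $N_0$ such that, for every $N\ge N_0$, neither the profile
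$I_N$ of the plane nor the profile $J_N$ of the sphere is concave.
\end{theorem}

\begin{proof}
If (H) held, then Propositions \ref{prop4.2} and \ref{prop4.4} would give
$c\Lambda^2\le CR^2/m$, that is, $c\rho^{-12}\le C\rho^{-20}$, for all large
$R$. This is false. So some $I_{N_0}$ is not concave, and by
Proposition \ref{prop2.1}(a) no $I_N$ with $N\ge N_0$ is concave.

For the sphere it suffices to show that $t^{-1}J_N(t^2v)\to I_N(v)$ as
$t\to0$, since a pointwise limit of concave functions is concave. The Lambert
azimuthal chart preserves area, and on a disc of radius $O(t)$ about its center
it changes lengths by a factor $1+o(1)$. Transplanting a rescaled planar
minimizer gives $J_N(t^2v)\le(1+o(1))\,tI_N(v)$.

Conversely, a minimizer on the sphere is bounded by a finite network
\cite{Morgan}, which has length $O(t)$. Cover each component of the network by
a disc whose radius is the length of that component, and merge discs which
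intersect. This produces disjoint closed discs whose radii add up to $O(t)$.
Their complement is connected and has area close to $4\pi$, so it lies in the
exterior chamber. Mapping the discs to disjoint planar discs by Lambert charts
gives $tI_N(v)\le(1+o(1))J_N(t^2v)$.
\end{proof}

\begin{remark}
(a) The proof uses compactness and gives no explicit value of $N_0$. The flower
described in section \ref{sec-1} suggests that concavity may already fail for
$N=8$, but we do not prove this.

(b) Theorem \ref{thm4.1} does not decide whether the chambers of planar
minimizers are connected, or whether their pressures are positive. It shows
that, for large $N$, these properties cannot be obtained from concavity. The
concavity question in $\R^n$ for $n\ge3$ is not settled here.
\end{remark}

\end{document}
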